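\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\HH{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\AA{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\qed}{\hfill$\square$}

\begin{document}

\title{On the topological complexity of manifolds with intermediate Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

How complicated can the topology of a closed manifold be if its curvature is bounded below? For Ricci curvature there is a great deal of freedom. Sha and Yang \cite{SY} showed that positive Ricci curvature does not bound the Betti numbers. Perelman \cite{Pe} showed that this remains so under a lower volume bound. Bazaikin and Matvienko \cite{BM} blew up singular points inside arbitrarily small balls and obtained Ricci-positive moment-angle manifolds, including one with nontrivial Massey products. Bounds on Ricci curvature, diameter and volume do control the fundamental group, by a theorem of Anderson \cite{An}. For sectional curvature the picture is the opposite. Gromov \cite{Gr} bounded the Betti numbers, and with a lower volume bound there are only finitely many homotopy types \cite{GP} and, outside dimension three, finitely many homeomorphism types \cite{GPW}.

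In this article we study where one behaviour gives way to the other. An $n$-manifold has $Ric_k\geq -k\kappa$ if
$$
K(e_0,e_1)+\ldots+K(e_0,e_k)\geq -k\kappa
$$
for all orthonormal vectors $e_0,\ldots,e_k$. For $k=1$ this is a bound on sectional curvature, and for $k=n-1$ on Ricci curvature. Let $\M=\M(n,k,D,v)$ be the class of closed connected $n$-manifolds with $Ric_k\geq -k$, diameter at most $D$ and volume at least $v>0$. Two spaces have the same {\it homotopy $m$-type} if their $m$-th Postnikov sections are homotopy equivalent. Our main result is the following.

\vskip0.2cm

{\bf Theorem}. {\it Let $n\geq 4$ and $2k\leq n+1$.

1) The class $\M$ contains only finitely many homotopy $(n-k-1)$-types, and the Betti numbers of its members over all fields are uniformly bounded. If $2k\leq n$, there are only finitely many possibilities for $H_*(M;\Z)$.

2) If $k=2$, then $\M$ contains only finitely many homeomorphism types and, for $n\geq5$, only finitely many diffeomorphism types.}

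\vskip0.2cm

Thus in degrees below $n-k$ the homotopy groups, the torsion in homology, and the cup and Massey products all come from a finite list. Part 2 extends the theorem of Grove, Petersen and Wu to $Ric_2$. In dimension four this is optimal, since Perelman's manifolds have $Ric_3>0$. The volume bound cannot be dropped, as lens spaces show. Without a volume condition, Reiser and Wraith \cite{RW1,RW2} constructed manifolds with $Ric_k>0$ and unbounded Betti numbers for $k\geq\lfloor n/2\rfloor+2$, and for $k=n/2+1$ in dimensions $8$ and $16$.

The main new tool is Theorem 2, which replaces the isotopy lemma of Grove and Shiohama \cite{GS} when Toponogov's theorem is not available. It needs no volume bound, and it also gives a diameter sphere theorem for $Ric_2$ (Theorem 7). The use of $k$-convex functions for $Ric_k$ goes back to Sha, Wu and Shen \cite{Sha,Wu,Shen}. The closest earlier work is that of Reiser and Zarei \cite{RZ}, who proved a vanishing theorem for local Betti numbers under the same three bounds. The case $s=0$ of Lemma 3 below is a statement of that kind, and we claim no novelty for it.

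Our method leaves two questions open.

\vskip0.2cm

{\bf Question 1}. {\it Is the number of homotopy $(n-k-1)$-types in $\M$ finite for every $k$?}

\vskip0.2cm

In the proof of this finiteness statement, the hypothesis $2k\leq n+1$ is used only in Theorem 3.

\vskip0.2cm

{\bf Question 2}. {\it For which $k\geq3$ does $\M$ contain only finitely many homotopy types?}

\vskip0.2cm

Our argument does not control the attaching maps of the cells of dimension greater than $n-k$.

\section{Intermediate Ricci curvature and limit spaces}

All manifolds are complete and connected, and $1\leq k\leq n-1$. We write $\tr_\Pi$ for the trace of a quadratic form on a subspace $\Pi$, and put $R_v(e)=\langle R(e,v)v,e\rangle$. Suppose that $Ric_k\geq-k\kappa$ with $\kappa\geq0$. Looking at the eigenvalues of $R_v$, we get
$$
\tr_\Pi R_v\geq -l\kappa|v|^2\quad\mbox{if }\dim\Pi=l>k,\mbox{ or if }\dim\Pi=l=k\mbox{ and }\Pi\perp v.\eqno{(1)}
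$$
An arbitrary $k$-plane is obtained from one orthogonal to $v$ by tilting one basis vector towards $v$. Hence
$$
\tr_\Pi R_v\geq -k\kappa|v|^2-\Lambda|v_\Pi|^2,\eqno{(2)}
$$
where $v_\Pi$ is the projection of $v$ to $\Pi$ and $\Lambda$ bounds the absolute value of the sectional curvature at the point. Constants such as $\Lambda$ may depend on the manifold.

Let $(M_i,p_i)$ be $n$-manifolds with $Ric_k\geq-k\kappa_i$, $0\leq\kappa_i\leq1$, and with $\vol B(p_i,1)$ bounded away from zero. Suppose that they converge to $(X,p)$ in the Gromov--Hausdorff sense. We regard all these spaces as subsets of one metric space. For $A\subset X$, the open $r$-neighborhoods of $A$ in $X$ and in $M_i$ are denoted by $A^r$ and $A_i^r$, and $d_A$ is the distance to $A$. The sequence is called {\it conical} if $\kappa_i\to0$ and $X$ is a metric cone with vertex $p$. Since $Ric\geq-(n-1)\kappa_i$, the following results are available.

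(A) Volumes of balls converge to the $n$-dimensional Hausdorff measure of the limit balls. If $\kappa_i\to0$ and $\vol B(x,r)/r^n$ does not depend on $r$, then $X$ is a cone with vertex $x$. In particular, all tangent cones of limit spaces are metric cones \cite{Co,CC1,CC2}.

(B) Such a cone splits as $\R^s\times C$, where $C$ is a cone with vertex $o$, in such a way that its vertices are exactly the points of $\R^s\times\{o\}$ \cite{CN1}.

(C) If the sequence is conical and $X=\R^s\times C$, $p=(0,o)$, then on every ball $B(p_i,L)$ there are smooth functions $b_i,x_{i,1},\ldots,x_{i,s}$ with
$$
\Delta b_i=n,\qquad \Delta x_{i,a}=0,\qquad |\nabla x_{i,a}|\leq1+o(1).
$$
They converge uniformly to $\frac12d(p,\cdot)^2$ and to the coordinates of $\R^s$ \cite{CC1,CJN,CN2}.

In any splitting $\R^s\times C$ we call $\R^s\times\{o\}$ the {\it axis}, and denote the distance to it by $\varrho$.

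{\bf Example}. If $\R^{k-1}\times N$ has $Ric_k\geq0$, then $N$ has nonnegative sectional curvature. So one expects that no topology is hidden near a point of $X$ at which a tangent cone splits off $\R^{k-1}$. The remaining points form a set of dimension at most $k-2$, which complexes of low dimension should be able to avoid. Sections 4 and 5 make these two expectations precise, and Section 6 deduces the following stability statement.

\vskip0.2cm

{\bf Theorem 1}. {\it Let $n\geq4$, $2k\leq n+1$, and let $M_i\in\M$ be a convergent sequence. Then all $M_i$ with large $i$ have the same homotopy $(n-k-1)$-type. Moreover, there is one finite complex through which the inclusion of the $(n-k)$-skeleton of each such $M_i$ factors up to homotopy.}

\section{Partially convex functions}

We consider inequalities of the form
$$
\tr_\Pi\nabla^2f+\Lambda\big|df|_\Pi\big|^2\geq df(W)+\sigma\quad\mbox{for all $l$-planes }\Pi,\eqno{(3)}
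$$
where $\Lambda\geq0$ and $\sigma$ are constants and $W$ is a continuous vector field. A continuous function $f$ satisfies (3) {\it in the support sense} if near each point $z$ there is a smooth $\phi_z\leq f$ with $\phi_z(z)=f(z)$ that satisfies (3) at $z$. We require that the sizes of these neighborhoods and the $C^3$-norms of the $\phi_z$ be uniform on compact sets. The next lemma is a variant of Wu's smoothing theorem \cite{Wu}.

\vskip0.2cm

{\bf Lemma 1}. {\it Let $f$ satisfy (3) in the support sense near a compact set $N$, and let $\tau>0$. Then there is a smooth function $F$ with $|F-f|<\tau$ on $N$ that satisfies (3) on $N$ with the constants $2\Lambda$ and $\sigma-\tau$. If $|\nabla\phi_z(z)|\leq1$ for all $z$, then $|\nabla F|\leq2$.}

\vskip0.2cm

{\bf Proof}. Put $\psi_z=\phi_z-\theta\, d(z,\cdot)^2$. For small $\theta$ and $r$, the function $\psi_z$ satisfies (3) on $B(z,r)$ with $\sigma-\tau/2$, and $\psi_z\leq f-\theta r^2$ on $B(z,2r)\setminus B(z,r)$. Choose finitely many points $z_a$ so that every point of $N$ lies in some $B(z_a,r)$ and has $\psi_a>f-\theta r^2/2$ there. Let $\chi_a$ be a cutoff function equal to $1$ on $B(z_a,r)$ and supported in $B(z_a,2r)$. Put
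$$
F=\beta^{-1}\log\sum_a\chi_ae^{\beta\psi_a}.
$$
At a point $x\in N$, the terms with $x\notin B(z_a,r)$ affect $F$ and its first two derivatives by an amount that tends to zero uniformly as $\beta\to\infty$. Omitting them, we have
$$
dF=\sum c_a\,d\psi_a,\qquad \nabla^2F=\sum c_a\big(\nabla^2\psi_a+\beta(d\psi_a-dF)^2\big),
$$
with $c_a\geq0$ and $\sum c_a=1$. Since $|d\psi_a|^2\leq2|d\psi_a-dF|^2+2|dF|^2$ on any plane, the claim follows for large $\beta$. \qed

\vskip0.2cm

Suppose that $l=k$ and $\sigma>\tau$. At a critical point the Hessian of $F$ then has positive trace on every $k$-plane. After a small perturbation, all critical points of $F$ in $N$ are nondegenerate and of index at most $k-1$. We say that such a function has {\it low index}. If $F^{-1}[a,b]$ is a compact subset of $N$ and $a,b$ are regular values, then $\{F\leq b\}$ is obtained from $\{F\leq a\}$ by attaching cells of dimension at most $k-1$.

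We call $f$ {\it admissible} if on each compact set it satisfies (3) in the support sense with $l=k$, $W=0$ and some $\Lambda,\sigma>0$. A maximum of finitely many admissible functions is admissible. In this case $e^{2\Lambda F}$ is {\it strictly $k$-convex}: its Hessian has positive trace on every $k$-plane.

\vskip0.2cm

{\bf Theorem 2}. {\it For all $n$, $\ell$ and $\tau>0$ there is $\eps>0$ with the following property. Let $M^n$ have $Ric_k\geq-k$, let $A,A'\subset M$ be closed, and let $N\subset M$ be compact. Suppose that in the $5$-neighborhood of $N$
$$
d_A\geq1,\qquad d_{A'}\geq1,\qquad |d_A+d_{A'}-\ell|\leq\eps .
$$
Then there is a function $F$ of low index on $N$ with $|F+d_{A'}|<\tau$.}

\vskip0.2cm

The idea is to perturb the distance to $A'$ by letting its geodesics feel the potential $d_A$ for a short time. At a critical point, the derivative of $d_A$ along some of these curves must rise quickly from about $0$ to about $1$. This forces $d_A$ to be very concave on the $k$-planes transverse to them.

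\vskip0.2cm

{\bf Proof}. Put $\lambda=5n+3$, $\delta=\sqrt\eps$ and $w(t)=\lambda\max(1-t/\delta,0)$. The constants in $O(\cdot)$ depend only on $n$.

Let $y$ be the point at distance $1/2$ from $z$ on a shortest path from $z$ to $A$. The function $d_A(y)+d(y,\cdot)$ is smooth near $z$ and touches $d_A$ from above. By the index form and (1), its Hessian has trace at most $3n$ on every $(k+1)$-plane. Lemma 1, applied to $-d_A$, gives a smooth function $u$ on the closed $4$-neighborhood $U$ of $N$ with
$$
|u-d_A|\leq\eps,\qquad|\nabla u|\leq2,\qquad \tr_\Pi\nabla^2u\leq4n\quad(\dim\Pi=k+1).\eqno{(4)}
$$
For $z$ in the $1$-neighborhood of $N$ and curves $\gamma:[0,1]\to U$ with $\gamma(0)=z$, put
$$
\AA(\gamma)=d_{A'}(\gamma(1))+\int_0^1\Big(\frac12|\dot\gamma|^2+w(t)\,u(\gamma(t))\Big)dt,\qquad f(z)=-\frac12-\min_\gamma\AA(\gamma).
$$
Then $f=-d_{A'}+O((\ell+1)\delta)$.

Let $\gamma$ be a minimizer. Comparison with the constant curve shows that its length is less than $3$. So it lies in the interior of $U$ and satisfies $\nabla_t\dot\gamma=w\nabla u$. On $[\delta,1]$ it runs with unit speed along a shortest path to $A'$. Hence $|\dot\gamma|=1+O(\delta)$ throughout. Comparing $\gamma$ with a unit speed shortest path from $z$ to $A'$, we get $d_{A'}(\gamma(\delta))\leq d_{A'}(z)-\delta+O(\delta^2)$. By the hypothesis and (4),
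$$
u(\gamma(\delta))-u(z)\geq\delta-O(\delta^2).\eqno{(5)}
$$

Put $T=\dot\gamma/|\dot\gamma|$. Extend each $e\in T_zM$ to a field $E$ along $\gamma$ by the equation $E'=\langle E,T\rangle T'-\langle E,T'\rangle T$. This transport is isometric and preserves $T$. We have $E'=O(|e|)$ on $[0,\delta]$ and $E'=0$ afterwards. Put $V=(1-t)E$ and
$$
\phi(\exp_ze)=-\frac12-\AA\big(t\mapsto\exp_{\gamma(t)}V(t)\big).
$$
This is a smooth lower support function for $f$ at $z$. The variation formulas give $\nabla\phi(z)=\dot\gamma(0)$ and
$$
-\nabla^2\phi(e,e)=\int_0^1\big(|V'|^2-R_{\dot\gamma}(V)+w\nabla^2u(V,V)\big)dt.
$$
Let $\Pi$ be a $k$-plane orthogonal to $\dot\gamma(0)$. Its transport $\Pi_t$ is orthogonal to $T$, so (1) applies to it. By (4), $\tr_{\Pi_t}\nabla^2u\leq4n-\nabla^2u(T,T)$. Also $\nabla^2u(\dot\gamma,\dot\gamma)=(u\circ\gamma)''-w|\nabla u|^2$. Summing over an orthonormal basis of $\Pi$, we obtain
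$$
-\tr_\Pi\nabla^2\phi\leq5n+O(\delta)-\int_0^\delta\mu\,(u\circ\gamma)''dt,\qquad\mu=\frac{w(1-t)^2}{|\dot\gamma|^2}.
$$
Here $\mu(0)=\lambda+O(\delta)$, $\mu(\delta)=0$ and $\mu'=-\lambda/\delta+O(1)$. Integration by parts and (5) give
$$
-\int_0^\delta\mu\,(u\circ\gamma)''dt=\lambda\,d\phi(\nabla u)-\frac\lambda\delta\big(u(\gamma(\delta))-u(z)\big)+O(\delta)\leq\lambda\,d\phi(\nabla u)-\lambda+O(\delta).
$$
For small $\delta$ it follows that
$$
\tr_\Pi\nabla^2\phi\geq2-\lambda\,d\phi(\nabla u)\quad\mbox{for all $k$-planes }\Pi\subset\ker d\phi.
$$
The functions $\phi$ have uniformly bounded $C^3$-norms on the given manifold, and $|d\phi|\geq1/2$ at $z$. So for large $\Lambda$ they satisfy (3) on all $k$-planes, with $W=-\lambda\nabla u$ and $\sigma=1$. Lemma 1 completes the proof. \qed

\vskip0.2cm

The second source of partially convex functions turns a bound on the Laplacian into a bound on $k$-planes. Its proof uses the contact argument of the Alexandrov--Bakelman--Pucci method, as in \cite{Ca}.

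\vskip0.2cm

{\bf Lemma 2}. {\it Let $Ric_k\geq-k\kappa$. Let $h$ be a smooth function near a closed ball $\bar B$, with $\Delta h\geq n-k+\frac12$, and put
$$
f(z)=\max_{q\in\bar B}\Big(h(q)-\frac12d(z,q)^2\Big).
$$
Suppose that for all $z$ in an open set $U$, every maximum point $q$ is interior to $\bar B$ and satisfies $8n\kappa\,d(z,q)^2\leq1$. Then $f$ is admissible on $U$.}

\vskip0.2cm

{\bf Proof}. Let $\gamma:[0,1]\to M$ be a shortest geodesic from $z$ to a maximum point $q$. For $e\in T_zM$ let $E$ be the parallel field with $E(0)=e$. Varying $\gamma$ by the fields $tE$, we find from maximality that $\nabla h(q)=\dot\gamma(1)$ and
$$
Q(e)=|e|^2-\int_0^1t^2R_{\dot\gamma}(E)\,dt-\nabla^2h(E(1),E(1))\geq0.
$$
Therefore $\tr_\Pi Q\leq\tr Q\leq n+\frac18-\Delta h\leq k-\frac38$ for every $k$-plane $\Pi$.

Varying $\gamma$ by the fields $E$ gives the lower support function
$$
\phi(\exp_ze)=h(\exp_qE(1))-\frac12\int_0^1\big|\partial_t\exp_{\gamma(t)}E(t)\big|^2dt.
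$$
It has $\nabla\phi(z)=\dot\gamma(0)$ and
$$
\nabla^2\phi(e,e)=|e|^2-Q(e)+\int_0^1(1-t^2)R_{\dot\gamma}(E)\,dt.
$$
By (2), $\tr_\Pi\nabla^2\phi+\Lambda|d\phi|_\Pi|^2\geq\frac14$. \qed

\vskip0.2cm

{\bf Lemma 3}. {\it Let a conical sequence converge to $\R^s\times C$ with $s\leq k-1$. Let $\psi$ be a smooth function on $\R^s$ with $|\nabla^2\psi|\leq1/(32n^2)$. Then on every ball the function $\varrho^2+\psi(x)$ is a uniform limit of admissible functions on $M_i$.}

\vskip0.2cm

{\bf Proof}. Put $t=1-\frac1{4n}$ and $\alpha=\frac{t}{2(1-t)}<2n$. The function
$$
\chi(\xi)=\min_x\Big(\alpha\psi(x)+\frac12|x-\xi|^2\Big)
$$
is smooth and has $|\nabla^2\chi|\leq\frac1{8n}$. By Legendre duality, $\max_\xi(\chi(\xi)-\frac12|x-\xi|^2)=\alpha\psi(x)$. With the functions from (C), put
$$
h_i=t\Big(b_i-\frac12\sum_ax_{i,a}^2\Big)+\chi(x_{i,1},\ldots,x_{i,s}).
$$
Then $\Delta h_i\geq t(n-s)-\frac18-o(1)\geq n-k+\frac12$ for large $i$, and $h_i\to h=\frac t2\varrho^2+\chi(x)$.

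In the cone $C$ the maximum of $\frac t2\varrho(y')^2-\frac12d(y,y')^2$ over $y'$ is attained on the ray through $y$ and equals $\alpha\varrho(y)^2$. Hence
$$
\max_q\Big(h(q)-\frac12d(z,q)^2\Big)=\alpha(\varrho^2+\psi)(z).
$$
The expression being maximized tends to $-\infty$ as $q\to\infty$, uniformly for bounded $z$. So Lemma 2 applies to $h_i$ on a sufficiently large fixed ball when $i$ is large. \qed

\vskip0.2cm

{\bf Remark 1}. For $s=0$ the lemma shows that a nearly conical ball lies in a slightly larger domain with the homotopy type of a $(k-1)$-complex. Thus a blow-up which inserts a homologically nontrivial $\C P^{n/2-1}$ into such a ball, as in \cite{BM}, is possible only for $k=n-1$.

\vskip0.2cm

{\bf Lemma 4}. {\it Let $F_0,F_1$ be strictly $k$-convex near the compact closure of $\Omega=\{F_0<0\}$. Let zero be a regular value of $F_0$, of $F_1$ and of $(F_0,F_1)$. Let $g$ be a map of a finite complex of dimension at most $n-k$ into $M$ which misses $\bar\Omega\cap\{F_1\leq0\}$. Then $g$ can be pushed off any given compact subset of $\Omega$ by a homotopy that moves points only inside $\Omega\cap\{F_1>0\}$.}

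\vskip0.2cm

{\bf Proof}. Put $F=F_1+\Theta(F_0)$. Here $\Theta$ is smooth and convex on $(-\infty,0)$, vanishes on $(-\infty,-\theta]$ and tends to infinity at $0$. Then $F$ is proper and strictly $k$-convex on $\Omega$.

For small $\theta$, the covectors $dF$ and $dF_1$ are nonzero and never opposite along $\Omega\cap\{F_1=0\}$. Indeed, they are equal where $F_0\leq-\theta$, and elsewhere on this set $dF_0$ and $dF_1$ are independent. Perturb $F$ to a function of low index, and choose a gradient-like field that increases $F_1$ along $\{F_1=0\}$. Its upward flow preserves $\{F_1>0\}$.

The descending manifolds have dimension at most $k-1$, so after a small perturbation $g$ misses them. The upward flow, cut off at a high level, then carries $g$ off any prescribed sublevel set of $F$. \qed

\section{Contractibility of small balls at singular points}

Let $M_i\to X$ be as in Section 2. A point $x=\lim x_i$ of $X$ is called {\it tame} if for every $R>0$ there is $r>0$ such that $B(x_i,r)$ is contractible in $B(x_i,R)$ for all large $i$.

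\vskip0.2cm

{\bf Theorem 3}. {\it Let $2k\leq n+1$. If some tangent cone of $X$ at $x$ splits off $\R^{k-1}$, then $x$ is tame.}

\vskip0.2cm

{\bf Proof}. Suppose that $x$ is not tame, and let $\lambda_j\to0$ be scales giving this tangent cone. For some $R$ and each $j$ there are arbitrarily large $i$ such that $B(x_i,\lambda_j/j)$ is not contractible in $B(x_i,R)$. Rescaling by $1/\lambda_j$ gives a conical sequence whose vertex is not tame. So it suffices to show that the vertex $p$ is tame for a conical sequence with limit $X=\R^{k-1}\times C$.

Fix $R$ and arbitrary local systems $\LL_i$ on $B(p_i,R)$. For compact sets $K_0\subset K\subset B(p,R)$ consider the inverse system
$$
\HH_j(K,K_0)=\Big\{\big(H_j(K_i^r,(K_0)_i^r;\LL_i)\big)_i\Big\}_{r\to0}.
$$
We regard it as a pro-object in the abelian category of sequences of abelian groups, taken modulo sequences that vanish for large $i$. Thus $\HH_j(K,K_0)=0$ means that for every $r$ there is $r'<r$ such that the map from level $r'$ to level $r$ is zero for all large $i$.

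The sets $K_i^r$ are open, and the systems $K_i^r\cap (K')_i^r$ and $(K\cap K')_i^r$ are interleaved. So $\HH$ satisfies excision and has the exact sequences of triples and of Mayer--Vietoris. All convex sets below are nonempty compact subsets of the axis lying in $B(p,R/10)$.

{\bf Step 1}. {\it If $K'\subset K$ are convex, then $\HH_*(K')\to\HH_*(K)$ is an isomorphism.}

Let $N_\rho(K)=\{d_K\leq\rho\}$, where $0<\rho\leq R/5$. We first show that $\HH_*(N_\rho(K),K)=0$. Given a small $r$, consider in $M_i$ the sets
$$
A_i=\{d_K\leq r/8\},\quad A_i'=\{d_K\geq\rho+2r\},\quad N_i=\{r/4\leq d_K\leq\rho+r\}.
$$
Every point of $X\setminus K$ lies on a ray from $K$ along which $d_K$ grows with unit speed. Hence $d_{A_i}+d_{A_i'}$ converges to a constant near $N_i$. Multiply distances by $100/r$ and apply Theorem 2 twice, exchanging $A_i$ and $A_i'$. We obtain two sequences of Morse functions on $N_i$, both converging to $d_K$. The indices of the first are at most $k-1$, and those of the second are at least $n-k+1$.

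For either sequence, take the pair of domains bounded by regular levels near $\rho+r/2$ and $r/2$. This pair is sandwiched between the $r/4$-neighborhood and the $r$-neighborhood of $(N_\rho(K),K)$. Its homology vanishes in degrees $j\geq k$ for the first sequence, and in degrees $j\leq n-k$ for the second. Since $2k\leq n+1$, every degree is covered.

Now take $\rho=R/5$. In the chain
$$
K'\subset K\subset N_\rho(K')\subset N_\rho(K)
$$
both compositions of two consecutive inclusions induce isomorphisms. Therefore each inclusion does.

{\bf Step 2}. {\it If $\Delta$ is an $s$-simplex in the axis, then $\HH_j(\Delta,\partial\Delta)\cong\HH_{j-s}(p)$.}

For $s=0$ this follows from Step 1. For $s>0$, let $\Delta'$ be a facet and let $\Gamma$ be the union of the other facets. These facets and all their intersections are convex sets containing the vertex opposite to $\Delta'$. By Step 1 and Mayer--Vietoris, $\HH_*(\Delta,\Gamma)=0$. Hence
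$$
\HH_j(\Delta,\partial\Delta)\cong\HH_{j-1}(\partial\Delta,\Gamma)\cong\HH_{j-1}(\Delta',\partial\Delta'),
$$
and we conclude by induction.

{\bf Step 3}. {\it If $\dim\Delta=k-1$, then $\HH_j(\Delta,\partial\Delta)=0$ for $j\geq k$.}

Given $r$, choose a smooth function $\psi\geq0$ on $\R^{k-1}$, constant near infinity, with the following properties. It vanishes on $\partial\Delta$ and is at most $2$ on $\Delta$. It is at least $2$ outside the $r/2$-neighborhood of $\partial\Delta$, and at least $4$ outside the $r/2$-neighborhood of $\Delta$. For small $\theta>0$, Lemmas 3 and 1 give functions of low index on $M_i$ converging to $\varrho^2+\theta\psi$. Their sublevel sets at levels near $3\theta$ and $\theta$ form a pair with no homology in degrees $j\geq k$. For large $i$ this pair lies in the $r$-neighborhood of $(\Delta,\partial\Delta)$ and contains a fixed smaller neighborhood of it.

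{\bf Step 4}. By Steps 2 and 3,
$$
\HH_j(p)=0\quad\mbox{for all }j\geq1.\eqno{(6)}
$$
This holds for every subsequence and all coefficients $\LL_i$.

It follows that for some $r$ the map $\pi_1B(p_i,r)\to\pi_1B(p_i,R)$ is trivial for all large $i$. Otherwise, along a subsequence, there are loops $g_i\subset B(p_i,r_i)$ with $r_i\to0$ that are nontrivial in $B(p_i,R)$. Let $\LL_i$ be the local system which computes the homology of the covering of $B(p_i,R)$ with fundamental group $\langle g_i\rangle$. The closed lift of $g_i$ is nonzero in the first homology of this covering, contrary to (6).

We finish with the usual eventual Hurewicz argument. We claim that for every $j$ and $R$ there is $r$ such that, for large $i$, the inclusion $B(p_i,r)\subset B(p_i,R)$ factors up to homotopy through a $j$-connected complex. For $j=1$ this has just been shown. For $j\geq2$, compose two inclusions that factor through $(j-1)$-connected complexes, placing between them an inclusion that is zero on $H_j(\cdot\,;\Z)$. The resulting map between the two complexes is zero on $H_j=\pi_j$. So it factors through a $j$-connected complex. For $j=n$ the claim says that $p$ is tame. \qed

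\vskip0.2cm

For $k=2$ no splitting is needed.

\vskip0.2cm

{\bf Theorem 4}. {\it There are $L$ and $r_0>0$ such that, in every $M\in\M(n,2,D,v)$, each ball of radius $r\leq r_0$ is contractible in the concentric ball of radius $Lr$.}

\vskip0.2cm

{\bf Proof}. Otherwise there are balls $B(x_i,r_i)\subset M_i$ with $r_i\leq i^{-2}$ that are not contractible in $B(x_i,ir_i)$. The Bishop--Gromov quotient at $x_i$ is monotone and lies between two positive constants. By (A), there are scales $\lambda_i$ with $r_i\ll\lambda_i\ll ir_i$ such that a subsequence of $(\lambda_i^{-1}M_i,x_i)$ is conical. Rescale, so that $\lambda_i=1$ and $r_i\to0$.

Lemma 3 with $s=0$ gives a domain $\Omega_i$ with $B(x_i,2)\subset\Omega_i\subset B(x_i,3)$ whose component containing $x_i$ is homotopy equivalent to a graph. The inclusion of $B(x_i,r_i)$ in this component is not null-homotopic, so it is nontrivial on $\pi_1$. Thus some loop $g$ at $x_i$ of length at most $3r_i$ has infinite order in the free group $\pi_1(\Omega_i,x_i)$.

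Now we argue as in \cite{An}. In the universal covering of this component, take the lift of $B(x_i,1/2)$ to a Dirichlet domain. Its translates by $g,g^2,\ldots,g^N$, where $N=\lfloor1/(6r_i)\rfloor$, are disjoint up to measure zero and lie in a ball of radius $1$. Bishop's inequality bounds $N\vol B(x_i,1/2)$ from above. This is impossible for large $i$. \qed

\section{Pushing complexes off the singular set}

In this section $M_i\in\M$ converge to $X$. Let $S$ be the set of points of $X$ at which no tangent cone splits off $\R^{k-1}$.

We call a compact set $Z\subset X$ {\it $\eta$-thin} if the following holds for all sufficiently small $\rho$ and all $z\in Z$. After distances are divided by $\rho$, the ball $B(z,1/\eta)$ is $\eta$-close to the ball about the vertex of some cone $\R^s\times C$ with $s\leq k-1$. The approximation takes $z$ to the vertex and $Z\cap B(z,1/\eta)$ into the $\eta$-neighborhood of the axis. The next lemma is a standard consequence of cone splitting, compare \cite{CN1}.

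\vskip0.2cm

{\bf Lemma 5}. {\it For every $\eta>0$, the set $S$ is a countable union of compact $\eta$-thin sets.}

\vskip0.2cm

{\bf Proof}. Let $V(x,\rho)$ be the Bishop--Gromov quotient of $X$, which is monotone in $\rho$. Given $\eps,\delta,\theta,\rho_0$, let $Z$ be the set of points $x$ such that for all $\rho\leq\rho_0$:

1) $(\rho^{-1}X,x)$ has pointed Gromov--Hausdorff distance at least $\eps$ from every product $\R^{k-1}\times Y$;

2) $\theta\leq V(x,\rho)\leq\theta+\delta$.

The set $Z$ is a compact subset of $S$. It is $\eta$-thin if $\delta=\delta(\eps,\eta)$ is small enough. Indeed, otherwise take sets with $\delta\to0$, rescale at offending points by scales much smaller than $\rho_0$, and pass to a limit. By (A), the limit space is a cone with vertex at each limit point of these sets. By (B) these points lie on one axis, which by 1) has dimension less than $k-1$. This is a contradiction.

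Every point of $S$ belongs to such a set $Z$ with rational $\eps,\theta,\rho_0$ and with $\delta=\delta(\eps,\eta)$. \qed

\vskip0.2cm

{\bf Lemma 6}. {\it There is $\eta=\eta(n,D,v)>0$ with the following property. Let $Z\subset X$ be $\eta$-thin, $E\subset X$ compact and $\eps>0$. For every sufficiently small $\rho$ there is $\delta>0$ such that, for large $i$, any map of a finite complex of dimension at most $n-k$ into $E_i^\eps$ is homotopic to a map into $E_i^{3\eps}\setminus Z_i^\delta$. The homotopy moves points only inside $Z_i^{\rho}$.}

\vskip0.2cm

{\bf Proof}. Rescale so that $\rho=1$; then $\eps$ is as large as we wish. Put
$$
c=\frac1{64n^2},\qquad\tau=\frac c{10},\qquad L=6+\sqrt{7/c},\qquad T=Z_i^2.
$$
For $q\in T$ take the cone $\R^s\times C$ associated with a nearest point of $Z$. Let $x$ and $\varrho$ be the Euclidean coordinate and the distance to the axis, transferred to $M_i$ by the approximation. By Lemma 3 and compactness, if $\eta$ is small and $i$ is large, there is an admissible function $f_q$ on $B(q,L)$ that is as close as we wish to
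$$
\varrho^2-c\,|x-x(q)|^2+c\big(d_Z(q)^2-\varrho(q)^2\big).
$$
The required smallness of $\eta$ depends only on $n,D,v$ and the desired accuracy.

Up to small errors, this expression behaves as follows. At $q$ it is at least $c\,d_Z(q)^2$. At a point $z$ of $Z$ it equals $c(d_Z(q)^2-d(q,z)^2)\leq0$. On $T$ we have $\varrho\leq2$ and $|x-x(q)|\geq d(q,\cdot)-4$. So there is $\delta=\delta(n)>0$ such that, within $B(q,L)$:

(a) $f_q\geq c\,d_Z^2-\tau$ on $B(q,\delta)$;

(b) $f_q\leq\tau$ on $Z_i^{2\delta}$;

(c) $f_q\leq6$ on $T$, and $f_q\leq-1$ on $T\setminus B(q,L-1)$.

The function $\chi=10(2-d_E/\eps)$ oscillates by less than $\tau$ on balls of radius $L$. Let $q$ run over a finite $\delta$-dense subset of $T$, and define on $T$
$$
f_0=\max_qf_q,\qquad f_1=\max_q\big(f_q+\chi(q)\big),
$$
using at each point the functions defined there. By (a) and (c), neither maximum is attained near the boundary of $B(q,L)$. Hence $f_0$ and $f_1$ are admissible. Moreover, $|f_1-f_0-\chi|\leq\tau$, and on $T$ we have
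$$
f_0-\frac c2\leq-4\tau\ \mbox{ on }Z_i^{2\delta},\qquad f_0-\frac c2\geq4\tau\ \mbox{ outside }Z_i^1,
$$
$$
f_1>1\ \mbox{ on }E_i^\eps,\qquad f_1<-1\ \mbox{ outside }E_i^{3\eps}.
$$
Smooth $f_0-c/2$ and $f_1$ on $\{d_Z\leq3/2\}$ by Lemma 1, add small generic constants, and compose with $t\mapsto e^{2\Lambda t}-1$. We obtain strictly $k$-convex functions $F_0$ and $F_1$ with the same signs on the four sets above. Lemma 4 now pushes the given map off the closure of $Z_i^\delta$, moving points only inside $Z_i^1\cap E_i^{3\eps}$. \qed

\vskip0.2cm

{\bf Theorem 5}. {\it For every compact $K\subset X\setminus S$, possibly empty, there is a compact $K'\subset X\setminus S$ containing $K$ with the following property. For each $\delta>0$ there is $\eps>0$ such that, for large $i$, any map of a finite complex of dimension at most $n-k$ into $M_i$ is homotopic to a map into $(K')_i^\delta$. The homotopy does not move the points that are mapped into $K_i^\eps$.}

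\vskip0.2cm

{\bf Proof}. Write $S=\bigcup_{j\geq1}Z_j$, with $Z_j$ compact and $\eta$-thin for the constant $\eta$ of Lemma 6. Put $E_0=X$ and $\eps_1=1$. Given $E_{j-1}$ and $\eps_j$, apply Lemma 6 to $Z_j$, $E_{j-1}$ and $\eps_j$, with $\rho$ less than half the distance from $Z_j$ to $K$. Let $\delta_j$ be the resulting number, and put
$$
E_j=\{d_{E_{j-1}}\leq3\eps_j\}\setminus Z_j^{\delta_j},\qquad\eps_{j+1}=\frac1{10}\min(\eps_j,\delta_j).
$$
For large $i$, the first $j$ homotopies take any given map into $(E_j)_i^{\eps_{j+1}}$. They are stationary on a fixed neighborhood of $K$.

The compact sets $E_j^+=\{d_{E_j}\leq4\eps_{j+1}\}$ decrease with $j$, and $E_j^+$ is disjoint from $Z_j$. Let $K'=K\cup\bigcap_jE_j^+$. For any $\delta$, some $E_j^+$ lies in the $\delta/2$-neighborhood of $K'$, and the first $j$ homotopies give the required deformation. \qed

\section{The finiteness theorems}

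We need two known facts about controlled contractibility.

\vskip0.2cm

{\bf Theorem 6} \cite{GPW,Fe}. {\it Let $n\geq4$. Consider a Gromov--Hausdorff precompact class of closed Riemannian $n$-manifolds in which, for fixed $L$ and $r_0$, every ball of radius $r\leq r_0$ is contractible in the concentric ball of radius $Lr$. This class contains only finitely many homeomorphism types and, for $n\geq5$, only finitely many diffeomorphism types.}

\vskip0.2cm

The second fact is the localized form of Petersen's construction \cite{Pt}.

\vskip0.2cm

{\bf Lemma 7}. {\it Let $K\subset X$ be a compact set of tame points, and let $r>0$. There is $\delta>0$ such that for all large $i$ and $j$:

1) there is a map $K_i^\delta\to M_j$ that moves points by less than $r$ and factors through a finite complex independent of $i$ and $j$;

2) any two $\delta$-close maps of a finite complex of dimension at most $n$ into $K_i^\delta$ are homotopic in $M_i$.}

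\vskip0.2cm

{\bf Proof}. By compactness, choose radii $r_0\ll r_1\ll\ldots\ll r_{n+1}\ll r$ such that, for large $i$, every ball of radius $10r_a$ that meets $K_i^{r_a}$ is contractible in the concentric ball of radius $r_{a+1}$. Cover $K$ by finitely many balls of radius $r_0$ centered in $K$, and let $\delta\ll r_0$.

A partition of unity maps $K_i^\delta$ to the nerve of this cover. Cellular approximation moves the map into the $n$-skeleton without leaving simplices. Send the vertices of the nerve to nearby points of $M_j$, and extend over the skeleta using the chosen radii. This proves 1). For 2), subdivide the complex finely and extend over prisms in the same way. \qed

\vskip0.2cm

{\bf Proof of Theorem 1}. Put $m=n-k$. Apply Theorem 5 to the empty set to get $K$, and then to $K$ to get $K'$. By Theorem 3 both sets consist of tame points. We make the following choices in order, with $i$ and $j$ large.

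Let $\delta_0$ be a constant for which part 2) of Lemma 7 holds for $K'$. Choose $\delta_1<\delta_0/3$ and maps $G_{ij}:(K')_i^{\delta_1}\to M_j$ that move points by less than $\delta_0/3$. Let $\eps<\delta_1$ be given by Theorem 5 for $K$, $K'$ and $\delta_1$. Finally, choose $\delta_2<\eps/2$ and maps $F_{ij}:K_i^{\delta_2}\to K_j^\eps$ that move points by less than $\eps/2$.

Let $P_i$ be the $m$-skeleton of a triangulation of $M_i$. By the choice of $K$, its inclusion is homotopic to a map $\iota_i:P_i\to K_i^{\delta_2}$. As a map to $M_i$, $\iota_i$ is $m$-connected. Put $f_{ij}=F_{ij}\iota_i:P_i\to M_j$. By the choice of $\delta_0$,
$$
G_{ji}f_{ij}\simeq\iota_i,\qquad G_{ij}\iota_i\simeq f_{ij}.\eqno{(7)}
$$
For $j=i$ we also have $f_{ii}\simeq\iota_i$, and $f_{ii}$ factors through a fixed finite complex. This proves the last assertion of the theorem. It remains to show that $f_{ij}$ induces isomorphisms on $\pi_a$ for $a\leq m-1$.

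Let $\alpha:S^a\to P_i$ be such that $f_{ij}\alpha$ is null-homotopic in $M_j$. By Theorem 5, the null-homotopy can be pushed into $(K')_j^{\delta_1}$ without moving its boundary. Applying $G_{ji}$ and using (7), we see that $\iota_i\alpha$ is null-homotopic. Hence so is $\alpha$, which proves injectivity.

Now restrict $f_{ji}$ to the $(m-1)$-skeleton $P$ of $P_j$. This restriction is homotopic in $M_i$ to $\iota_ih$ for some $h:P\to P_i$. The homotopy is defined on an $m$-dimensional complex and has both ends in $K_i^\eps$. Push it into $(K')_i^{\delta_1}$ relative to the ends, and apply $G_{ij}$. By (7) we obtain $\iota_j|_P\simeq f_{ij}h$. Since $\iota_j|_P$ is surjective on $\pi_a$, so is $f_{ij}$.

Thus $M_i$ and $M_j$ both have the $(m-1)$-type of $P_i$. \qed

\vskip0.2cm

{\bf Proof of the main theorem}. By Gromov's precompactness theorem, every sequence in $\M$ has a convergent subsequence. So Theorem 1 implies that $\M$ contains finitely many $(m-1)$-types, where $m=n-k$. It also bounds the Betti numbers in degrees at most $m$, with coefficients in any field and possibly twisted by the orientation character. Since $2m\geq n-1$, Poincar\'e duality bounds the remaining Betti numbers.

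Let $2k\leq n$, so that $k\leq m$. The $(m-1)$-type determines homology and cohomology with local coefficients in degrees less than $m$. It also leaves only finitely many choices for the orientation character $\omega$. For $j>k$ we have $H_j(M;\Z)\cong H^{n-j}(M;\Z^\omega)$ with $n-j<m$. So every integral homology group lies in a finite list, except possibly $H_k$ when $n=2k$. In that case the rank of $H_k$ is bounded, and its torsion is isomorphic to that of $H_{k-1}(M;\Z^\omega)$. This proves part 1.

Part 2 follows from Theorems 4 and 6. \qed

\vskip0.2cm

We close with an application of Theorem 2 in which no volume bound is assumed.

\vskip0.2cm

{\bf Theorem 7}. {\it For every $n\geq4$ there is $\eps>0$ such that a closed $n$-manifold with $Ric_2\geq2$ and diameter at least $\pi-\eps$ is homeomorphic to a sphere.}

\vskip0.2cm

{\bf Proof}. We have $Ric\geq n-1$, so by Cheng's theorem we may assume that the diameter is less than $\pi$. Let $d(p,q)\geq\pi-\eps$. By the Bishop--Gromov inequality, $d_p+d_q-\pi$ is uniformly small when $\eps$ is small.

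Vary a shortest geodesic of length $\ell>\pi/2$ from $p$ by the fields $E\sin t/\sin\ell$, with $E$ parallel. This gives an upper support function for $d_p$ whose Hessian has trace at most $2\cot\ell<0$ on the $2$-planes orthogonal to the geodesic. Hence $-d_p$ is admissible on $\{d_p>\pi/2\}$, and the same holds for $q$.

Consider the $(n-2)$-skeleton of $M$. By general position, the upward flow of a function of low index close to $-d_p$ pushes it into $\{d_p\leq0.61\pi\}$. Next apply Theorem 2, after rescaling, with $A=\{q\}$, $A'=\{p\}$ and $N=\{0.3\pi\leq d_p\leq0.7\pi\}$. The resulting flow pushes the skeleton into $B(p,\pi/3)$. This ball lies in a compact sublevel set of a function of low index close to $-d_q$, and that set is homotopy equivalent to a graph.

So the inclusion of the $(n-2)$-skeleton factors through a graph. It follows that $H_j(M;\Z)=0$ for $2\leq j\leq n-2$, and that the finite group $\pi_1(M)$ is a retract of a free group. Thus $M$ is a homotopy sphere, and the theorems of Smale and Freedman apply. \qed

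\begin{thebibliography}{99}

\bibitem{An} M.~T.~Anderson, Short geodesics and gravitational instantons, J. Differential Geom. 31 (1990), 265--275.

\bibitem{BM} Ya.~V.~Bazaikin, I.~V.~Matvienko, On the moment-angle manifolds with positive Ricci curvature, arXiv:1011.5371.

\bibitem{Ca} X.~Cabr\'e, Nondivergent elliptic equations on manifolds with nonnegative curvature, Comm. Pure Appl. Math. 50 (1997), 623--665.

\bibitem{CC1} J.~Cheeger, T.~H.~Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996), 189--237.

\bibitem{CC2} J.~Cheeger, T.~H.~Colding, On the structure of spaces with Ricci curvature bounded below. I, J. Differential Geom. 46 (1997), 406--480.

\bibitem{CJN} J.~Cheeger, W.~Jiang, A.~Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021), 407--538.

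\bibitem{CN1} J.~Cheeger, A.~Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013), 321--339.

\bibitem{CN2} J.~Cheeger, A.~Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015), 1093--1165.

\bibitem{Co} T.~H.~Colding, Ricci curvature and volume convergence, Ann. of Math. 145 (1997), 477--501.

\bibitem{Fe} S.~C.~Ferry, Topological finiteness theorems for manifolds in Gromov--Hausdorff space, Duke Math. J. 74 (1994), 95--106.

\bibitem{Gr} M.~Gromov, Curvature, diameter and Betti numbers, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem{GP} K.~Grove, P.~Petersen, Bounding homotopy types by geometry, Ann. of Math. 128 (1988), 195--206.

\bibitem{GPW} K.~Grove, P.~Petersen, J.-Y.~Wu, Geometric finiteness theorems via controlled topology, Invent. Math. 99 (1990), 205--213; erratum, 104 (1991), 221--222.

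\bibitem{GS} K.~Grove, K.~Shiohama, A generalized sphere theorem, Ann. of Math. 106 (1977), 201--211.

\bibitem{Pe} G.~Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in: Comparison Geometry, MSRI Publ. 30 (1997), 157--163.

\bibitem{Pt} P.~Petersen, A finiteness theorem for metric spaces, J. Differential Geom. 31 (1990), 387--395.

\bibitem{RW1} P.~Reiser, D.~J.~Wraith, Intermediate Ricci curvatures and Gromov's Betti number bound, J. Geom. Anal. 33 (2023), arXiv:2208.13438.

\bibitem{RW2} P.~Reiser, D.~J.~Wraith, Positive intermediate Ricci curvature on connected sums, arXiv:2310.02746.

\bibitem{RZ} P.~Reiser, M.~Zarei, Local topology of Riemannian manifolds with lower intermediate Ricci curvature bounds, arXiv:2609.10268.

\bibitem{Sha} J.-P.~Sha, $p$-convex Riemannian manifolds, Invent. Math. 83 (1986), 437--447.

\bibitem{SY} J.-P.~Sha, D.~Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, J. Differential Geom. 33 (1991), 127--137.

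\bibitem{Shen} Z.~Shen, On complete manifolds of nonnegative $k$th-Ricci curvature, Trans. Amer. Math. Soc. 338 (1993), 289--310.

\bibitem{Wu} H.~Wu, Manifolds of partially positive curvature, Indiana Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}

\end{document}
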